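\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bld}{\operatorname{bld}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{Building log canonical singularities\\ by specializing linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

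We give a short proof of the quadratic bound of Angehrn--Siu and Koll\'ar for building log canonical singularities, in the form stated by Ambro. It uses no subadjunction, no theory of minimal log canonical centers and no tie-breaking.

A second argument, from the same prerequisites, lowers the bound $n(n+1)/2$ to the optimal value $n$. As an application, Fujita's freeness conjecture holds for Kawamata log terminal pairs.

\tableofcontents

\section*{Introduction}

Vanishing theorems produce a section of an adjoint line bundle which is nonzero at a point $x$, once we have a divisor for which $x$ is a log canonical center. One therefore wants such a divisor of small degree. Let $(X,B)$ be a projective log variety of dimension $n\ge1$, Kawamata log terminal (klt) at $x$, and let $H$ be an ample $\Q$-Cartier divisor. Following F.~Ambro \cite{Am1}, set
$$
\bld_x(B;H)=\inf\{c>0;\ a(x;B+D)=0 \text{ for some effective } D\sim cH\}.
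$$
The condition on $D$ means that $(X,B+D)$ is log canonical (lc) at $x$, and that some divisor with center $x$ has log discrepancy zero. We call $H$ {\em normalized at $x$} if $\deg_Z(H):=H^{\dim Z}\cdot Z\ge1$ for every subvariety $Z\subseteq X$ through $x$. Two examples show what to expect:
\begin{itemize}
\item[(1)] If $X$ is a curve and $B=0$, then $\bld_x(0;H)=1/\deg H$.
\item[(2)] If $H$ is a hyperplane in ${\mathbb P}^n$, then $\bld_x(0;H)=n$. We may take $n$ general hyperplanes through $x$, and a smaller degree would give a section of $K_X+nH$.
\end{itemize}

\begin{main}\label{A} {\rm (cf. \cite[Theorem 5.6]{Am1}, \cite[Theorem 6.4]{Ko})}
If $H$ is normalized at $x$, then
$$\bld_x(B;H)\le \tfrac12 n(n+1),$$
and the inequality is strict for $n\ge2$.
\end{main}

This is the main application in \cite{Am1}, where strict inequality is asserted for all $n$. By (1), curves must be excepted. The argument printed there gives strictness when $H^n>1$, and we cover $H^n=1$ as well.

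The bound is due to U.~Angehrn and Y.-T.~Siu \cite{AS} for nonsingular varieties, and to J.~Koll\'ar \cite{Ko} for klt pairs. They cut down an lc center $Z$ by a limit of divisors singular at general points of $Z$. Koll\'ar uses tie-breaking to make $Z$ the whole non-klt locus near $x$, degenerates divisors on $Z$ over a curve, and lifts them to $X$. Ambro works on the minimal lc center, using its normality, tie-breaking, and the Hodge-theoretic positivity theorem of Y.~Kawamata \cite{Ka2}.

We keep the plan of Angehrn--Siu and Koll\'ar, but we take the limit of {\em linear systems on $X$}, each spanned by the sections vanishing on $Z$ and one further section. These systems form a projective space, so the limit exists and there is no family to lift. Each has base locus strictly inside $Z$, so the new center lies strictly inside $Z$, whatever other centers pass through $x$. Thus $Z$ need not be minimal, isolated or normal. As in the earlier proofs, the semicontinuity of log canonical thresholds is used to pass to the limit.

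Section 1 recalls standard facts. Section 2 proves Theorem~\ref{A}: the whole induction is Proposition~\ref{cut}, and Lemma~\ref{strict} is needed only to exclude equality. Section 3 is independent of Section 2. There we specialize flags of linear systems, and a longer argument gives the best bound that depends only on $n$.

\begin{main}\label{B}
If $H$ is normalized at $x$, then $\bld_x(B;H)\le n$.
\end{main}

For nonsingular $X$, $B=0$ and Cartier $H$, J.~Han \cite{Ha} obtained a linear bound with constant $1.776\ldots$ by refining the method of S.~Helmke \cite{He}. In the same setting, the OpenAI preprint \cite{Op} proves that $K_X+(n+1)H$ is free. To our knowledge Theorem~\ref{B} is new. It proves the conjecture $\bld_x(B;H)\le a(x;B)$ of \cite{Am1} at nonsingular points outside $\Supp B$; we do not prove that conjecture in general.

\section*{Acknowledgments}

The perturbation $(1-\delta)D$ and the estimate at a general point in Proposition~\ref{cut} come from \cite{AS,Ko}. Section 3 takes three ideas from \cite{Op}: to optimize over bases and valuations together, to encode a flag by one ideal, and to compare a tangential first variation with the Brunn--Minkowski inequality. What we add is Lemma~\ref{dom}, the piecewise linear invariant $\sigma_p$, and the recursion in $p$. These replace the exponential functional, the equality case analysis and the isolation step of \cite{Op}. Sums of orders over a basis appear in \cite{FO}, and counting initial exponents is Okounkov's method (see \cite{LM}).

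\section{The basics of log canonical thresholds}

\subsection{Prerequisites}

The ground field is algebraically closed of characteristic $0$, and points are closed. A {\em log variety} $(X,B)$ is a normal variety with an effective $\R$-divisor such that $K_X+B$ is $\R$-Cartier. If $B$ is rational, all divisors we construct are rational, and $\sim$ means $\sim_\Q$. If $B$ is not rational, we allow $\R$-divisors and $\sim_\R$ in the definition of $\bld_x$, as is necessary already on a curve.

A {\em valuation} is either $v=t\ord_E$, with $t\in\Q_{>0}$ and $E$ a prime divisor over $X$, or the trivial valuation $v=0$. In the first case $v$ has log discrepancy $a(v;B)=t\,a(E;B)$ and closed center $c_X(v)=c_X(E)$. In the second, it has log discrepancy $0$ and center $X$. We say that $v$ {\em passes through} $y$ if $y\in c_X(v)$.

If $(X,B)$ is klt at $y$ and $\fa$ is a nonzero ideal, then
$$
\lct_y(B;\fa)=\min\{a(v;B)/v(\fa);\ y\in c_X(v),\ v(\fa)>0\}.
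$$
This is $+\infty$ if $\fa$ does not vanish at $y$. Otherwise it is computed by a divisor on a log resolution. For a nonzero space of sections $V$, we define $v(V)$ and $\lct_y(B;V)$ using the base ideal.

\begin{lem}\label{bertini}
Let $(X,B)$ be klt at $x$, let $0\ne V\subseteq H^0(X,mH)$, and let $E$ compute $\gamma=\lct_x(B;V)<\infty$. There is an effective $M\sim\gamma mH$ such that $(X,B+M)$ is lc at $x$ and $a(E;B+M)=0$.
\end{lem}

\begin{proof}
Take $M=\frac{\gamma}{N}(M_1+\dots+M_N)$, where $N>\gamma$ and the $M_i$ are general members of $|V|$, and apply Bertini's theorem on a log resolution.
\end{proof}

\subsection{Valuations at a general point of a center}\label{mono}

Let $v=t\ord_E$ have center $Z$ of dimension $d>0$, with $E$ on a projective log resolution $\pi:Y\to X$. Over a general point $z\in Z$ there is a point $y\in E$ at which $E\to Z$ is smooth, and which lies on no component of $\pi^*(K_X+B)-K_Y$ other than $E$. Choose $z_1,\dots,z_d\in\cO_{X,z}$ restricting to local coordinates on $Z$. Complete them to local coordinates $y_1,\dots,y_{n-d},z_1,\dots,z_d$ on $Y$ at $y$, with $E=(y_1=0)$.

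For $\epsilon\in\Q_{>0}$, let $v_{z,\epsilon}$ be the monomial valuation with weight $t$ on $y_1$, weight $\epsilon$ on each $z_j$, and weight $0$ on the other coordinates. Its center on $X$ is $z$, and
\begin{equation}\label{disc}
a(v_{z,\epsilon};B)=a(v;B)+d\epsilon .
\end{equation}
If $v=0$, we take $Z=X$, local coordinates $z_1,\dots,z_n$ at a general point $z$, and $v_{z,\epsilon}=\epsilon\ord_z$. Then (\ref{disc}) holds with $d=n$.

\subsection{Semicontinuity}

The next fact is well known (cf. \cite[\S7]{Ko}, \cite[\S1]{Am2}). We recall how it follows from inversion of adjunction for a Cartier divisor \cite[Theorem 5.50]{KM}: {\em if $S$ is a normal Cartier divisor on a log variety $(W,\Delta)$, not a component of $\Delta$, and $(S,\Delta|_S)$ is klt, then $(W,S+\Delta)$ is purely log terminal near $S$.} The case of real $\Delta$ follows by writing it as a convex combination of nearby rational boundaries.

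\begin{prop}\label{semi}
Let $(U,B)$ be a klt log variety, $T$ a reduced scheme of finite type, and $\fa\subseteq\cO_{U\times T}$ an ideal whose restrictions $\fa_t\subseteq \cO_U$ are all nonzero. The function $(y,t)\mapsto\lct_y(B;\fa_t)$ takes finitely many values and is lower semicontinuous. Hence, if $T$ is projective, the set
$$\{y\in U;\ \lct_y(B;\fa_t)\le\gamma\text{ for some }t\in T\}$$
is closed for every $\gamma$.
\end{prop}

\begin{proof}
Suppose $T$ is nonsingular and irreducible. A log resolution of $(U\times T,B\times T,\fa)$ restricts to one of the general fiber. So for general $t$ and all $y$, our function equals $\lct_{(y,t)}(B\times T;\fa)$, which is lower semicontinuous with finitely many values. By noetherian induction, our function is constructible with finitely many values for any $T$.

We may therefore test semicontinuity along curves. Let $T$ be a nonsingular curve, $0\in T$, and $t\mapsto y_t$ a morphism to $U$. For general $t$,
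$$
\lct_{y_0}(B;\fa_0)\le\lct_{(y_0,0)}(B\times T;\fa)\le\lct_{(y_t,t)}(B\times T;\fa)=\lct_{y_t}(B;\fa_t).
$$
The first inequality is inversion of adjunction for $U\times0$, with $\fa$ replaced locally by an average of general members.
\end{proof}

\section{Building singularities}

From now on $(X,B)$, $x$ and $H$ are as in the Introduction, with $H$ normalized at $x$.

\subsection{Cutting down a center}

\begin{prop}\label{cut}
Let $D\sim cH$ be effective, with $(X,B+D)$ lc at $x$. Let $v$ be a valuation through $x$, possibly trivial, with $a(v;B+D)=0$ and center $Z$ of dimension $d>0$. Let $c'>d/\deg_Z(H)^{1/d}$. Then there are an effective $D'\sim c''H$ with $c''<c+c'$, and a divisor $E'$ over $X$, such that
$$
(X,B+D')\text{ is lc at }x,\qquad a(E';B+D')=0,\qquad x\in c_X(E')\subsetneq Z .
$$
\end{prop}

\begin{proof}
We may assume $v=\ord_E$ or $v=0$. Choose a rational $\theta$ with $d/c'<\theta<\deg_Z(H)^{1/d}$. Fix $m$ large and divisible, and put $q=\theta m$ and $V_0=H^0(X,\cI_Z(mH))$. Then $V_0$ has base locus $Z$, and
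$$
\dim H^0(X,mH)/V_0=\deg_Z(H)\frac{m^d}{d!}+O(m^{d-1})>\binom{q+d-1}{d}.
$$
Let $T$ be the projective space of all $V$ with $V_0\subset V\subseteq H^0(X,mH)$ and $\dim V/V_0=1$. By the count above, for each nonsingular point $z\in Z$ some $V_z\in T$ has base ideal contained in $\cI_Z+\fm_z^q$.

Choose a rational $\delta\in(0,1)$ so small that $\gamma=\delta\,a(v;B)+d/q$ satisfies $m\gamma<c'$. Set $B'=B+(1-\delta)D$. Then $(X,B')$ is klt near $x$, and $a(v;B')=\delta\,a(v;B)$. At a general $z\in Z$, the valuation $v_{z,1/q}$ is at least $1$ on $\cI_Z+\fm_z^q=\cI_Z+(z_1,\dots,z_d)^q$. So (\ref{disc}), applied to $B'$, gives $\lct_z(B';V_z)\le\gamma$. By Proposition~\ref{semi},
$$\lct_x(B';V)\le\gamma\quad\text{for some }V\in T.$$
Let $E'$ compute this threshold. Its center lies in the base locus of $V$, which is a proper subset of $Z$ because $V\supsetneq V_0$. Take $D'=(1-\delta)D+M$, with $M$ given by Lemma~\ref{bertini} for $B'$ and $V$.
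\end{proof}

\subsection{The quadratic bound}

Let $c_d$ be the infimum of all $c\ge0$ for which there is an effective $D\sim cH$, with $(X,B+D)$ lc at $x$, and a valuation $v$ through $x$ with $a(v;B+D)=0$ and $\dim c_X(v)\le d$.

\begin{proof}[Proof of Theorem~\ref{A}]
We have $c_n=0$ and $c_0=\bld_x(B;H)$. Proposition~\ref{cut} gives $c_{d-1}\le c_d+d$ for $1\le d\le n$. Hence $c_0\le 1+2+\dots+n$. For $n\ge2$, strictness follows from the next lemma.
\end{proof}

\begin{lem}\label{strict}
If $n\ge2$, then $c_{n-2}<n+(n-1)$.
\end{lem}

\begin{proof}
We are done if $c_{n-1}<n$. By Proposition~\ref{cut}, this holds when $H^n>1$. It also holds when $B$ has a component $P\ni x$ with coefficient $e>0$: repeat the proof for $D=0$ and $v=0$, taking $z$ general in $P$, where $a(\ord_z;B)=n-e$. So assume $H^n=1$ and $x\notin\Supp B$.

Take $m$ large and divisible and $q=3m/4$. Repeat the same proof with $T$ the Grassmannian of subspaces of $H^0(X,mH)$ of codimension $\binom{q+n-1}{n}$. We obtain $V$ with
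$$
\lct_x(B;V)\le n/q,\qquad \dim V=\bigl(1-(\tfrac34)^n\bigr)\frac{m^n}{n!}+O(m^{n-1}).
$$
If no prime divisor on $X$ computes this threshold, then Lemma~\ref{bertini} gives $c_{n-2}\le 4n/3<2n-1$. Suppose that $P\subset X$ computes it. Then $\ord_P(V)\ge q/n$.

Let $L$ be the pullback of a very ample $rH$ to a resolution $\pi:Y\to X$. For a divisor $G$ on $Y$, put $s=\lfloor G\cdot L^{n-1}/L^n\rfloor$. Then $h^0(G)=0$ if $s<0$, and $h^0(G)\le L^n\binom{s+n}{n}$ otherwise. This standard bound is clear on a curve. It follows in general by induction on $n$ and $s$ from $h^0(G)\le h^0(G-L)+h^0(G|_S)$, with $S\in|L|$ general. Apply it to $G=\pi^*(mH)-\frac qn\pi^{-1}_*P$. Since $\deg_P(H)\ge1$, we get
$$\dim V\le (m-q/n+rn)^n/n!.$$
For large $m$ this is impossible, because $(\frac34)^n+(1-\frac3{4n})^n<1$. Indeed, the left side is $\frac{61}{64}$ for $n=2$, and at most $\frac{27}{64}+\exp(-\frac34)$ for $n\ge3$.
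\end{proof}

\section{The optimal bound}

Fix a rational $b$ with $0<b<\bld_x(B;H)$. To prove Theorem~\ref{B}, we must show that $b\le n$.

Choose an integer $r\ge b$ with $rH$ very ample, and put $\kappa=b/r\le1$. Embed $X$ by $rH$ and remove a hyperplane not containing $x$. Let $R$ be the coordinate ring of the resulting affine variety, and $U\ni x$ its klt locus. Let $R_m\subseteq H^0(X,mrH)$ be the space of elements of $R$ given by polynomials of degree at most $m$, and let $\deg f$ be the least $m$ with $f\in R_m$. We write $a(v)$ for $a(v;B)$.

\subsection{Moving a valuation off the point}

The inequality $b<\bld_x(B;H)$ is used only in the following lemma.

\begin{lem}\label{dom}
Let $v$ have center $x$, and let $f_1,\dots,f_N\in R\setminus0$. There are a valuation $u$ through $x$ with $\dim c_X(u)>0$, and $\mu\in\Q_{\ge0}$, such that
$$
v(f_i)\le u(f_i)+\mu\deg f_i\ \text{ for all } i,\qquad a(u)+\kappa\mu\le a(v).
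$$
\end{lem}

\begin{proof}
Discard the constants from the list, and add a function $f_0$ of degree $1$ with $f_0(x)\ne0$. Choose a rational $\gamma>0$ with $\kappa\le a(v)/\gamma<\bld_x(B;H)/r$, and put $e_i=v(f_i)-\gamma\deg f_i$. If all $e_i\le0$, take $u=0$ and $\mu=\gamma$.

Otherwise the cone $\{q\in\R_{\ge0}^{N+1};\ \sum q_ie_i\ge0\}$ is generated by finitely many nonzero integral vectors. Scale them so that $m=\sum q_i\deg f_i$ is the same for all. The corresponding products $\prod f_i^{q_i}$ span a space $V\subseteq R_m$ with $v(V)\ge\gamma m$. Thus
$$rm\,\lct_x(B;V)\le r\,a(v)/\gamma<\bld_x(B;H).$$
By Lemma~\ref{bertini}, a valuation $w$ computing this threshold has a center of positive dimension. Scale it so that $w(V)=\gamma m$. Then $a(w)\le a(v)$, and the linear form $\sum q_i(w(f_i)-\gamma\deg f_i)$ is nonnegative on the cone. By Farkas' lemma there is a rational $s\ge0$ with
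$$w(f_i)-\gamma\deg f_i\ge se_i\quad\text{for all }i.$$
For $i=0$ this says $s\ge1$. Take $u=w/s$ and $\mu=\gamma(1-1/s)$.
\end{proof}

\subsection{Extremal weights}

\begin{defn}
A {\em weight} is a nonzero pair $\omega=(v,\lambda)$, with $v$ a valuation through $x$ and $\lambda\in\Q_{\ge0}$. Put
$$\omega(g)=v(g)+\lambda\deg g,\qquad a(\omega)=a(v)+\kappa\lambda>0.$$
Let $p\ge2$. A basis $f=(f_i)$ of $R_p$ is {\em graded} if it contains a basis of $R_m$ for each $m\le p$. Let $G(f,\omega)$ be the sum of the $p$ smallest numbers $\omega(f_i)$, and let
$$\sigma_p=\sup G(f,\omega)/a(\omega),$$
taken over all graded bases of $R_p$ and all weights.
\end{defn}

We have $m+1\le\dim R_m=O(m^n)$. So the weight $(0,1)$ gives a constant $C_0>0$ with
\begin{equation}\label{lower}
\sigma_p\ge C_0\,p^{1+1/n}.
\end{equation}
We will show that $\sigma_p\le p^{1+1/b+o(1)}$.

\begin{lem}\label{attain}
The supremum $\sigma_p$ is attained by a weight $\omega=(v,1)$ with $\dim c_X(v)>0$. For such a weight, every graded basis has at least $p$ elements with $\omega(f_i)\le p-1$.
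\end{lem}

\begin{proof}
Let $\tau$ be the coordinate on $\A^1$, and give $U\times\A^1$ the klt boundary $\Delta=B\times\A^1+(1-\kappa)(U\times0)$. Let $J_f$ be the ideal generated by the products $\prod_{i\in I}\tau^{\deg f_i}f_i$ with $\#I=p$. A nontrivial valuation $\tilde v$ through $(x,0)$ restricts to a divisorial or trivial valuation $v$ of $X$ \cite[Lemma 4.1]{BHJ}. It thus gives a weight $\omega=(v,\tilde v(\tau))$, and $\tilde v(J_f)=G(f,\omega)$.

Moreover $a(\tilde v;\Delta)\ge a(\omega)$. Indeed, if $v=t\ord_E$ with $E\subset Y$, the center of $\tilde v$ on $Y\times\A^1$ dominates $E$, and $E\times\A^1+Y\times0$ is an lc boundary at its generic point; if $v=0$, omit $E$. Conversely, every weight comes from a valuation monomial in $E$ and $\tau$, for which equality holds. Therefore
$$\max_\omega G(f,\omega)/a(\omega)=1/\lct_{(x,0)}(\Delta;J_f).$$
Graded bases form a variety, so the right side takes finitely many values by Proposition~\ref{semi}. Hence $\sigma_p$ is attained by some $f$ and $(v,\lambda)$. If $v$ has center $x$, replace this weight by the weight $(u,\lambda+\mu)$ given by Lemma~\ref{dom}.

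Now $Z=c_X(v)$ has positive dimension, so $\dim R_{p-1}|_Z\ge p$. Every graded basis therefore has $p$ elements of degree at most $p-1$ with $v(f_i)=0$. Since $\sigma_p>0$, this forces $\lambda>0$, and we rescale to $\lambda=1$.
\end{proof}

Fix $p$ and such a weight $\omega=(v,1)$, and let $Z=c_X(v)$ have dimension $d$. For general $z\in Z$, expand functions in the coordinates of \S\ref{mono}. Order the monomials $y^\alpha z^\beta$ first by $\alpha_1$, then by $|\beta|=\sum\beta_j$, then lexicographically. (If $v=0$ there is no $\alpha$.) The {\em exponent} of $g\in R\setminus0$ is that of its least monomial. Exponents add in products, and the exponent of $g$ determines $v(g)$.

By Gaussian elimination, $R_p$ has a graded basis $f$ with distinct exponents $(\alpha(i),\beta(i))$. The exponent of any nonzero element of $R_m$, $m\le p$, is then that of some $f_i$ of degree at most $m$. Call a set $I$ of $p$ indices {\em lowest} if $\omega(f_i)\le\omega(f_j)$ for all $i\in I$ and $j\notin I$. We estimate $\sum_{i\in I}|\beta(i)|$ from both sides.

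\subsection{An upper estimate}

\begin{lem}\label{upper}
There are a point $z$, a basis $f$ as above and a lowest set $I$ such that
$$G(f,\omega)=\sigma_p\,a(\omega)\qquad\text{and}\qquad\sum_{i\in I}|\beta(i)|\le d\,\sigma_p.$$
\end{lem}

\begin{proof}
{\it Step 1.} Attach real numbers $s_i$ to the elements of a graded basis. The sum of the $p$ smallest numbers $s_i+\deg f_i$ equals $\max_h\,[\,ph-\sum_i(h-s_i-\deg f_i)_+]$, and
$$
\sum_i(h-s_i-\deg f_i)_+=\int_\R\#\{i;\ \deg f_i\le h-s,\ s_i<s\}\,ds .
$$
So that sum is a nondecreasing function of the counts $\#\{i;\ \deg f_i\le m,\ s_i\ge s\}$, for $m\le p$. If $s_i=w(f_i)$ for a valuation $w$, these counts are at most $\dim\{g\in R_m;\ w(g)\ge s\}$. Equality holds for a basis compatible with both filtrations, and such a basis always exists. A graded basis with distinct exponents is one for $v$. This proves the first assertion, for every general $z$.

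{\it Step 2.} The numbers $|\beta(i)|$ are bounded independently of $z$. Indeed, $\ord_E$ takes finitely many values on $R_p\setminus0$. Hence $(f_i/y_1^{\ord_Ef_i})|_E$ represents a nonzero section of one of finitely many line bundles on the projective variety $E$. Its multiplicity at $y$ is therefore bounded, and is at least $|\beta(i)|$. If $v=0$, argue with $f_i$ on $X$.

It follows that one list of triples $(\deg f_i,v(f_i),|\beta(i)|)$ occurs for a dense set of points $z\in Z$. Fix a rational $\epsilon>0$ so small that, for these points,
$$v_{z,\epsilon}(f_i)=s_i:=v(f_i)+\epsilon|\beta(i)|,$$
and so small that the indices of the $p$ smallest numbers $s_i+\deg f_i$ form a lowest set $I$. Number the basis so that $s_1\ge s_2\ge\cdots$. We have $s_1>0$, since some nonzero element of $R_p$ vanishes at $z$.

{\it Step 3.} Let $T$ be the closed set of complete flags $V_1\subset V_2\subset\cdots$ in $R_p$ with
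$$\dim(V_j\cap R_m)\ge\#\{i\le j;\ \deg f_i\le m\}\quad\text{for all }j,m.$$
To a flag attach the ideal $\fa=\sum_{s_j>0}(V_j\cO_U)^{K/s_j}$, where $K$ is a fixed positive integer making the powers integral. For $z$ in our dense set, the flag spanned by $f_1,f_2,\dots$ lies in $T$ and has $v_{z,\epsilon}(\fa)\ge K$. So $\lct_z(B;\fa)\le(a(v)+d\epsilon)/K$ by (\ref{disc}).

By Proposition~\ref{semi}, some flag in $T$ satisfies the same inequality at $x$. Let $w$ compute its threshold, scaled so that $w(\fa)=K$. Then $a(w)\le a(v)+d\epsilon$ and $w(V_j)\ge s_j$ for all $j$. Hence
$$\dim\{g\in R_m;\ w(g)\ge s\}\ge\#\{i;\ \deg f_i\le m,\ s_i\ge s\}.$$
For a graded basis $f'$ compatible with $w$, Step 1 gives
$$
\sigma_p\,a(\omega)+\epsilon\sum_{i\in I}|\beta(i)|\le G(f',(w,1))\le\sigma_p\,(a(\omega)+d\epsilon).
$$
This proves the second assertion.
\end{proof}

\subsection{A lower estimate}

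We use the Brunn--Minkowski inequality (see \cite{Ga}): {\em nonempty compact sets $P,P'\subset\R^d$ satisfy $\operatorname{vol}(P+P')^{1/d}\ge\operatorname{vol}(P)^{1/d}+\operatorname{vol}(P')^{1/d}$.}

\begin{lem}\label{count}
Let $I$ be a lowest set and $h=\max_{i\in I}\omega(f_i)$. There is a constant $C$, depending only on $n$ and $r$, such that
$$r\bigl(ph-G(f,\omega)\bigr)\le\frac1d\sum_{i\in I}|\beta(i)|+Cp .$$
\end{lem}

\begin{proof}
{\it Step 1.} A function $g\in R_j$ with $g|_Z\ne0$ has exponent $(0,\beta)$, where $z^\beta$ is the least monomial of $g|_Z$. Let $S_j\subset\N^d$ be the set of these $\beta$. Then $\#S_j=\dim R_j|_Z$ and $S_i+S_j\subseteq S_{i+j}$. Also $S_1$ contains $0$ and the unit vectors, so $S_d\supseteq\{0,1\}^d$.

Since $H$ is normalized, $Z$ has degree at least $e=r^d$ in our embedding. Take general linear functions $l_0,\dots,l_d$. The function field of $Z$ has degree at least $e$ over the subfield generated by $l_1,\dots,l_d$, with primitive element $l_0$. So the monomials in $l_0,\dots,l_d$ of degree less than $e$ in $l_0$ are independent on $Z$. Hence $\#S_j\ge e(j-e)^d/d!$ for $j\ge e$.

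Put $\rho(\ell)=(d!\,\ell)^{1/d}$ and $C_1=n+r^n$. For every finite nonempty $\Gamma\subset\N^d$ and $j\ge0$, we claim that
\begin{equation}\label{bm}
\rho(\#(\Gamma+S_j))\ge\rho(\#\Gamma)+r(j-C_1).
\end{equation}
This is clear if $j\le C_1$. Otherwise let $Q=[0,1]^d$, and apply Brunn--Minkowski to $(\Gamma+Q)+(S_{j-d}+Q)\subseteq\Gamma+S_j+Q$.

{\it Step 2.} Fix $\alpha$. Renumber the indices $i\in I$ with $\alpha(i)=\alpha$ as $1,\dots,N$, in order of increasing degree. They all have the same $v(f_i)$. For $\ell\le N$, let $j\ge-1$ be the largest integer with $\omega(f_\ell)+j<h$.

Suppose $j\ge0$. Let $i\le\ell$, and let $g\in R_j$ be nonzero on $Z$. Then $\deg(f_ig)\le\deg f_\ell+j<h<p$, by Lemma~\ref{attain}. So the exponent of $f_ig$ is that of a basis element of degree at most $\deg f_\ell+j$, with the same $\alpha$. This element has weight less than $h$, hence its index is in $I$. Thus
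$$\{\beta(1),\dots,\beta(\ell)\}+S_j\subseteq\{\beta(1),\dots,\beta(N)\}.$$
By (\ref{bm}), and trivially if $j=-1$, we obtain
\begin{equation}\label{each}
r(h-\omega(f_\ell))\le\rho(N)-\rho(\ell)+r(C_1+1).
\end{equation}

We have $\sum_{\ell\le N}\rho(\ell)\ge\int_0^N\rho=\frac d{d+1}N\rho(N)$. Also, at most $(s+d)^d/d!$ points $\beta\in\N^d$ have $|\beta|\le s$, so the $\ell$-th smallest of the numbers $|\beta(i)|$ is at least $\rho(\ell)-d$. Therefore
$$
\sum_{\ell\le N}(\rho(N)-\rho(\ell))\le\frac1d\sum_{\ell\le N}\rho(\ell)\le\frac1d\sum_{i\le N}|\beta(i)|+N .
$$
Summing (\ref{each}) over $\ell$ and then over $\alpha$ proves the lemma, with $C=1+r(C_1+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $p\ge3$, and take $f$ and $I$ from Lemma~\ref{upper}. Lemma~\ref{count} gives
$$r\bigl(ph-\sigma_p\,a(\omega)\bigr)\le\sigma_p+Cp.$$
The basis $f$ contains a graded basis of $R_{p-1}$, whose $p-1$ smallest weights have sum at least $G(f,\omega)-h$. So $\sigma_{p-1}\ge\sigma_p-h/a(\omega)$. Since $r\,a(\omega)\ge r\kappa=b$, we get
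$$
p(\sigma_p-\sigma_{p-1})\le\frac{ph}{a(\omega)}\le\Bigl(1+\frac1b\Bigr)\sigma_p+\frac{Cp}{b}.
$$
By (\ref{lower}), $p=o(\sigma_p)$. Hence $\log\sigma_p-\log\sigma_{p-1}\le(1+\frac1b+o(1))/p$, and summing gives $\sigma_p\le p^{1+1/b+o(1)}$. Comparison with (\ref{lower}) yields $b\le n$.
\end{proof}

\subsection{Freeness of adjoint line bundles}

The passage to global generation is standard (cf. \cite[Proposition 2.3]{Ka1}). Let $\cI(X,B)$ denote the multiplier ideal.

\begin{cor}
Let $(X,B)$ be a projective log variety of dimension $n$, klt at $x$, and let $H$ be ample and normalized at $x$. If $L\equiv K_X+B+hH$ is Cartier and $h>n$, then $\cI(X,B)\otimes\cO_X(L)$ is generated by global sections at $x$.
\end{cor}

\begin{proof}
By Theorem~\ref{B}, there is an effective $D\sim cH$ with $c<h$ and $a(x;B+D)=0$. Let $M$ be a general hyperplane section through $x$. For $0<\delta\ll\epsilon\ll1$, set $B'=B+(1-\delta)D+\epsilon M$. Then $x$ is an isolated point of the non-klt locus of $(X,B')$, and $L-K_X-B'$ is ample. Nadel vanishing (cf. \cite[Theorem 2.16]{Ko}) gives $H^1(X,\cI(X,B')\otimes\cO_X(L))=0$. So some section of $L$ is nonzero at $x$ and lies in $\cI(X,B')\subseteq\cI(X,B)$ away from $x$.
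\end{proof}

An ample Cartier divisor $H$ is normalized at every point. Thus if $(X,B)$ is klt, every Cartier divisor $L\equiv K_X+B+hH$ with $h>n$ is free. For nonsingular $X$ and $B=0$, this recovers the theorem of \cite{Op}.

\end{document}
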